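\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\veps}{\varepsilon}
\newcommand{\nm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Amenable operator algebras are semisimple]{Amenable Operator Algebras and Ultraprime Banach Algebras are Semisimple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C.~J.~Read found a radical operator algebra whose bidual is semisimple. We give a method for producing irreducible representations, which shows where such behaviour must stop. Our first result is that a Banach algebra $A$ is semisimple whenever $\sup_{\nm k\le1}\nm{aka}\ge\kappa\nm a^2$ for all $a\in A$ and some $\kappa>0$. In particular every ultraprime Banach algebra is semisimple, and the bidual of a non-zero radical algebra is never isomorphic to a von Neumann algebra. We then prove that every amenable operator algebra is semisimple, so that none except zero is radical. Indeed its closed left ideals are intersections of maximal modular left ideals, its irreducible modules are Hilbert spaces, and its bounded homomorphisms have closed range. The same holds for all algebras with Gifford's total reduction property. Next we show that a separable ultraprime Banach algebra is primitive on both sides, which extends Dixmier's theorem on prime C*-algebras. Without separability the two sides can differ: we construct an ultraprime Banach algebra which is left primitive but not right primitive. The last section relates these results to earlier work.
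\end{abstract}

\maketitle

\section{Introduction}

Read's example \cite{R} shows that semisimplicity does not descend from $A^{**}$ to $A$, even when $A$ is an operator algebra, that is, a norm closed subalgebra of some $B(H)$. What, then, does force a Banach algebra to have irreducible representations? We answer three long-standing forms of this question.

\begin{itemize}
\item Radical Banach algebras can be amenable \cite{R2}. Can a non-zero radical \emph{operator} algebra be amenable? It cannot (Theorem \ref{semi}), and in fact amenable operator algebras share the basic representation theory of C*-algebras (Theorems \ref{range}, \ref{hilb} and \ref{dix}).
\item Must an ultraprime Banach algebra, in the sense of Mathieu \cite{M}, be semisimple? It must (Theorem \ref{main}), and it is primitive if it is separable and non-zero (Theorem \ref{prim}).
\item A ring can be primitive on one side only \cite{Be}. Can a Banach algebra? It can (Theorem \ref{oneside}).
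\end{itemize}

Scalars are complex, and ``irreducible'' always means algebraically irreducible. An algebra is left (right) primitive if it has a faithful irreducible left (right) module. We write $r(a)$ for the spectral radius, and $A^+$ for $A$ if $A$ is unital and for its unitization otherwise. Standard facts about the Jacobson radical may be found in \cite{BD}. In particular $r(ak)=0$ whenever $a$ is in the radical, and an ideal of a semisimple algebra is semisimple.

The rest of this section proves the simplest of our results, on which the later ones are built.

\begin{defn}
Let $A$ be a Banach algebra and $\kappa>0$. We call $A$ \emph{$\kappa$-ultraprime} if for all $a,b\in A$ there is $k\in A$ with $\nm k\le1$ and $\nm{akb}\ge\kappa\nm a\nm b$. We call $A$ \emph{$\kappa$-ultrasemiprime} if this holds whenever $a=b$. We omit $\kappa$ when its value does not matter.
\end{defn}

If $a,u\in A$ and $1-au$ is invertible in $A^+$, we put $a^u=(1-au)^{-1}a\in A$. Then $(1-au)^{-1}=1+a^uu$, and for every $h\in A$,
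\begin{equation}\label{add}
1-a(u+h)=(1-au)(1-a^uh).
\end{equation}
So $a^{u+h}$ exists if and only if $(a^u)^h$ does, and then the two are equal.

\begin{lemma}\label{amp}
Let $b\ne0$ and $k$ be elements of a Banach algebra with $\nm{bkb}\ge\kappa\nm b^2$, and let $t>0$. There is $\zeta\in\bC$ with $|\zeta|\le t/(\kappa\nm b)$ such that $b^{\zeta k}$ exists and $\nm{b^{\zeta k}}\ge t\nm b$.
\end{lemma}

\begin{proof}
Put $\rho=t/(\kappa\nm b)$, and $f(\zeta)=b^{\zeta k}$ where this exists. Suppose first that $1-\zeta bk$ is invertible for all $|\zeta|\le\rho$. Then $f$ is holomorphic near that disc and $f'(0)=bkb$. By Cauchy's estimate, $\max_{|\zeta|=\rho}\nm{f(\zeta)}\ge\rho\nm{bkb}\ge t\nm b$.

Otherwise let $\zeta_0$ be a point of least modulus at which $1-\zeta_0bk$ is not invertible, so $0<|\zeta_0|\le\rho$. As $\zeta$ tends to $\zeta_0$ along the segment from $0$, the norm of $(1-\zeta bk)^{-1}=1+\zeta f(\zeta)k$ tends to infinity. Hence so does $\nm{f(\zeta)}$.
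\end{proof}

\begin{thm}\label{main}
Let $A$ be a $\kappa$-ultrasemiprime Banach algebra. Then
\begin{equation}\label{spec}
\frac\kappa4\nm a\le\sup_{\nm k\le1}r(ak)\le\nm a\qquad(a\in A).
\end{equation}
In particular, $A$ is semisimple.
\end{thm}

\begin{proof}
Let $a\ne0$, and put $u_0=0$, $b_0=a$. Suppose $b_n=a^{u_n}\ne0$ has been defined. Choose $k_n$ with
\begin{equation}\label{kn}
\nm{k_n}\le1,\qquad\nm{b_nk_nb_n}\ge\kappa\nm{b_n}^2.
\end{equation}
Take $\zeta_n$ from Lemma \ref{amp} with $t=2$, and put $u_{n+1}=u_n+\zeta_nk_n$. By \eqref{add}, $b_{n+1}=a^{u_{n+1}}$ exists and equals $b_n^{\zeta_nk_n}$. Thus for all $m$,
\begin{equation}\label{tail}
\nm{b_{m+1}}\ge2\nm{b_m},\qquad\sum_{n\ge m}|\zeta_n|\le\frac4{\kappa\nm{b_m}}.
\end{equation}
So $u_n$ converges to some $u$ with $\nm u\le4/(\kappa\nm a)$. If $1-au$ were invertible, $b_n$ would converge to $a^u$, whereas $\nm{b_n}\to\infty$. Hence $r(au)\ge1$, and $k=u/\nm u$ gives the first inequality in \eqref{spec}. The second is trivial.
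\end{proof}

The hypothesis is also necessary for an estimate like \eqref{spec}, because $\nm{aka}\ge r(ak)^2$ when $\nm k\le1$.

\begin{cor}\label{ultra}
Let $A$ be a Banach algebra.

\noindent{\rm(a)} If $A^{**}$, with either Arens product, is ultrasemiprime, then $A$ is semisimple. This applies whenever $A^{**}$ is isomorphic to a C*-algebra.

\noindent{\rm(b)} Let $A_U$ be the ultrapower of $A$ along a free ultrafilter on $\bN$. Then $A_U$ is semisimple if and only if it is semiprime, if and only if $A$ is ultrasemiprime.
\end{cor}

\begin{proof}
(a) For $a\in A$, the map $F\mapsto aFa$ on $A^{**}$ is the second adjoint of $k\mapsto aka$, so the two have the same norm. Hence $A$ is ultrasemiprime. A C*-algebra is $1$-ultrasemiprime, as $k=a^*/\nm a$ shows, and being ultrasemiprime is invariant under Banach algebra isomorphisms.

(b) If $A$ is ultrasemiprime then so is $A_U$, which is therefore semisimple, and hence semiprime. If $A$ is not, there are unit vectors $a_n$ with $\sup_{\nm k\le1}\nm{a_nka_n}\to0$. They define a non-zero $a\in A_U$ with $aA_Ua=0$, and the ideal generated by $a$ has cube zero.
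\end{proof}

So although the bidual of Read's algebra is semisimple, these ultrapowers of it contain non-zero nilpotent ideals. The same is true for every Banach algebra with non-zero radical.

\section{The main construction}

Our aim in this section is to build, inside an amenable operator algebra, a substitute for the element $a^*(aa^*+\veps^2)^{-1}$ of a C*-algebra.

\begin{defn}[Gifford \cite{Gi}]
An operator algebra $A$ has the \emph{total reduction property} if, for every bounded representation of $A$ on a Hilbert space, every closed invariant subspace has a closed invariant complement.
\end{defn}

Every amenable operator algebra has this property \cite{Gi}; we recall why. The unitization of $A$ has a bounded approximate diagonal, a net of tensors $\sum_ix_i\otimes y_i$ (see \cite{Ru}). Let $Q$ be the orthogonal projection onto an invariant subspace $G$. A weak operator cluster point of the operators $\sum_ix_iQy_i$ commutes with $A$, maps into $G$ and is the identity on $G$. Its kernel is the required complement.

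\begin{defn}
From now until the end of Section 4, $A\subset B(H_0)$ is an operator algebra with the total reduction property. Enlarging $H_0$, we assume $1\notin A$, and we put $\cA=A+\bC1$. Let $\cC$ be the C*-algebra generated by $\cA$, let $\cH$ be the space of its universal representation, and let $\cM$ be the weak-* closure of $\cA$ in $B(\cH)$.
\end{defn}

The Banach algebra $\cM$ is isometrically isomorphic to $\cA^{**}$, with the same weak-* topology \cite[Section 2.5]{BL}. By Goldstine's theorem the unit ball of $\cA$ is weak-* dense in that of $\cM$. Being convex, it is then also dense in the strong-* operator topology.

The following uniformity is also due to Gifford. Representations of $\cC$ are understood to be unital $*$-representations.

\begin{lemma}\label{K}
There is $K\ge1$ such that, in every representation of $\cC$, every closed $\cA$-invariant subspace is the range of an idempotent of norm at most $K$ which commutes with $\cA$.
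\end{lemma}

\begin{proof}
Otherwise, for each $n$ there is an invariant subspace $G_n$ of a representation space $H_n$ admitting no such idempotent of norm at most $n$. By hypothesis there is a bounded idempotent $P$ from $\bigoplus H_n$ onto $\bigoplus G_n$ commuting with $\cA$. Its compression to $H_n$ commutes with $\cA$, maps into $G_n$ and is the identity on $G_n$. This is a contradiction for $n\ge\nm P$.
\end{proof}

We fix $K$ and put $C=4K^2$. Note that $1+2K\le C$. The next lemma turns estimates at single vectors into norm estimates.

\begin{lemma}\label{sep}
Let $E\subset\cA$ be a linear subspace, let $T_1,\ldots,T_n:E\to\cC$ be affine maps, and put $q(x)=\sum_jT_j(x)^*T_j(x)$. Suppose that for every state $\omega$ of $\cC$ there is $x\in E$ with $\omega(q(x))<4K^2$. Then there is $x\in E$ with $\nm{T_j(x)}\le2K$ for all $j$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of self-adjoint $h\in\cC$ with $h\ge q(x)$ for some $x\in E$. It is convex, because $T\mapsto T^*T$ is operator convex. Let $\Omega$ be the open convex set of self-adjoint $h$ for which $4K^2-h$ is positive and invertible. It suffices to show that $\Sigma$ meets $\Omega$.

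If it does not, there is a non-zero bounded self-adjoint functional $\omega$ with $\sup_\Omega\omega\le\inf_\Sigma\omega$. Since $\Omega$ is stable under subtraction of positive elements, $\omega$ is positive, and we may take it to be a state. Then $\omega(q(x))\ge4K^2$ for all $x\in E$, contrary to hypothesis.
\end{proof}

\begin{thm}\label{reg}
For every $a\in\cA$ and $\veps>0$ there is $x\in\cA$ with
\begin{equation}\label{regeq}
\nm{a-axa}\le\veps,\qquad\nm x\le C/\veps,\qquad\nm{ax}\le C.
\end{equation}
The same is true with $\cM$ in place of $\cA$.
\end{thm}

\begin{proof}
Put $\lambda=\veps/(2K)$. We apply Lemma \ref{sep} with $E=\cA$ and
\[
T_1(x)=\lambda x,\qquad T_2(x)=\lambda^{-1}(axa-a),\qquad T_3(x)=ax-1.
\]
Let $\omega$ be a state, with GNS space $H$ and unit cyclic vector $\xi$. The subspace
\[
G=\overline{\{(xa\xi,\lambda x\xi):x\in\cA\}}\subset H\oplus H
\]
is $\cA$-invariant. Let $P$ be an idempotent onto $G$ as in Lemma \ref{K}, and choose $x_n\in\cA$ with
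\[
(x_na\xi,\lambda x_n\xi)\longrightarrow P(\xi,0).
\]
Then $\lim\nm{T_1(x_n)\xi}\le K$. Now multiply by $a$. Since $P$ commutes with $a$ and fixes $(a\xi,\lambda\xi)$,
\[
(ax_na\xi,\lambda ax_n\xi)\longrightarrow P(a\xi,0)=(a\xi,\lambda\xi)-\lambda P(0,\xi).
\]
In other words $(T_2(x_n)\xi,T_3(x_n)\xi)\to-P(0,\xi)$, a vector of norm at most $K$. Hence $\lim\omega(q(x_n))\le2K^2$. Lemma \ref{sep} gives $x\in\cA$ with $\nm x\le2K/\lambda$, $\nm{axa-a}\le2K\lambda$ and $\nm{ax-1}\le2K$. This implies \eqref{regeq}.

If $a\in\cM$, take a bounded net $a_i$ in $\cA$ converging strong-* to $a$, and let $x_i$ satisfy \eqref{regeq} for $a_i$. Passing to a subnet, $x_i$ converges weak-* to some $x\in\cM$. Then $a_ix_i\to ax$ and $a_ix_ia_i\to axa$ in the weak operator topology, so \eqref{regeq} holds for $a$ and $x$.
\end{proof}

We shall also need a substitute for the support projection of a left ideal.

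\begin{lemma}\label{supp}
Let $L$ be a closed left ideal of $\cA$, and put $\cN=\{\xi\in\cH:L\xi=0\}$. There is an idempotent $p\in\cM$ with range $\cN$ and $\nm p\le C$. Moreover
\begin{equation}\label{disteq}
\dist(a,L)\le C\nm{a|_\cN}\qquad(a\in\cA).
\end{equation}
\end{lemma}

\begin{proof}
Fix $l_1,\ldots,l_n\in L$ and $t>0$. Given a state, with cyclic vector $\xi$, let $P$ be an idempotent onto $\overline{L\xi}$ as in Lemma \ref{K}. Choose $e_i\in L$ with $e_i\xi\to P\xi$. Then $\lim\nm{e_i\xi}\le K$, and $l_je_i\xi\to Pl_j\xi=l_j\xi$. So Lemma \ref{sep} applies with $E=L$ to the maps $e\mapsto e$ and $e\mapsto t(l_j-l_je)$. It gives $e\in L$ with $\nm e\le2K$ and $\nm{l_j-l_je}\le2K/t$ for all $j$.

Thus $L$ has a right approximate identity bounded by $2K$. Let $f\in\cM$ be a weak-* cluster point of it, and put $p=1-f$. Then $Lp=0$ and $f\cN=0$, so $p$ is an idempotent with range $\cN$, and $\nm p\le1+2K\le C$. Finally $af$ lies in the weak-* closure $L^{\perp\perp}$ of $L$. Hence
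\[
\dist(a,L)=\dist(a,L^{\perp\perp})\le\nm{ap}\le C\nm{a|_\cN}.\qedhere
\]
\end{proof}

\section{$A$ and $A^{**}$ are semisimple.}

\begin{thm}\label{semi}
Let $A$ be an operator algebra which is amenable, or more generally has the total reduction property. Then $A$ and $A^{**}$ are semisimple, and so is $A/I$ for every closed ideal $I$. In particular, $A$ is not radical unless it is zero.
\end{thm}

\begin{proof}
Let $a\in\cM$ be non-zero, and take $\veps=\nm a/2$ in Theorem \ref{reg}. Then $\nm{axa}\ge\nm a/2$ and $\nm x\le2C/\nm a$. Hence
\begin{equation}\label{kappa}
\cM\text{ is $\kappa$-ultrasemiprime, with }\kappa=1/(4C).
\end{equation}
The same argument applies to $\cA/I$: for $a\in\cA\setminus I$, take $\veps=\nm{a+I}/2$ and pass to the quotient. By Theorem \ref{main}, $\cM$ and $\cA/I$ are semisimple. So are their ideals $A^{**}$ and $A/I$, and we may take $I=0$.
\end{proof}

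A second iteration of Theorem \ref{reg} controls the homomorphic images of $A$.

\begin{thm}\label{range}
Every bounded homomorphism from $A$ into a Banach algebra has closed range. For a bounded homomorphism $\theta$ defined on $\cA$,
\begin{equation}\label{rangeeq}
\dist(a,\ker\theta)\le4C\nm\theta\nm{\theta(a)}\qquad(a\in\cA).
\end{equation}
\end{thm}

\begin{proof}
Suppose $\theta(a)\ne0$. Take $\veps=2C\nm\theta\nm{\theta(a)}$ in Theorem \ref{reg}, and put $a_1=axa$. Then
\[
\nm{a-a_1}\le2C\nm\theta\nm{\theta(a)},\qquad
\nm{\theta(a_1)}\le\nm{\theta(a)}^2\nm\theta C/\veps=\tfrac12\nm{\theta(a)}.
\]
Repeat this with $a_1$ in place of $a$, and so on, stopping if we reach $\ker\theta$. The resulting sequence converges to an element of $\ker\theta$ within $4C\nm\theta\nm{\theta(a)}$ of $a$. This proves \eqref{rangeeq}, so $\theta(\cA)$ is closed.

A homomorphism $A\to B$ extends to a homomorphism from $\cA$ into the algebra obtained by adjoining an identity to $B$. Its range is the intersection of $B$ with the range of the extension, and so is closed.
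\end{proof}

\section{The irreducible $A$-modules are Hilbert spaces.}

We now carry out the iteration of Theorem \ref{main} relative to a left ideal. Put $D=24C^4$.

\begin{thm}\label{left}
Let $L$ be a closed left ideal of $\cA$ and let $a\in\cA\setminus L$. There is $u\in\cA$ with $\nm u\le D/\dist(a,L)$ such that the left ideal $L+\cA(1-ua)$ is proper.
\end{thm}

Let $\cN$ and $p$ be as in Lemma \ref{supp}. For $u\in\cA$, let $m(u)$ be the least $m\ge0$ such that
\[
\nm{a\xi}\le m\nm{(1-ua)\xi}\qquad(\xi\in\cN),
\]
with $m(u)=\infty$ if there is none. The main step in the proof is the following.

\begin{lemma}\label{step}
If $0<m(u)<\infty$, there is $h\in\cA$ with $\nm h\le12C^3/m(u)$ and $m(u+h)\ge2m(u)$.
\end{lemma}

\begin{proof}
Write $m=m(u)$ and $T=(1-ua)p\in\cM$, and let $W=(1-ua)\cN$ be the range of $T$. For $\xi\in\cN$ we have $\nm\xi\le\nm{T\xi}+\nm u\nm{a\xi}$. So $\nm{T\xi}\ge\delta\nm\xi$ on $\cN$, where $\delta=(1+m\nm u)^{-1}$.

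Apply Theorem \ref{reg} to $T$, obtaining $x_\veps\in\cM$. Since $Tp=T$, we have
\[
\nm{T(p-px_\veps T)}\le\veps,\qquad\nm{Tpx_\veps}\le C.
\]
The operators $p-px_\veps T$ and $px_\veps$ map into $\cN$, so $\nm{p-px_\veps T}\le\veps/\delta$ and $\nm{px_\veps}\le C/\delta$. Let $y$ be a weak-* cluster point of $px_\veps$ as $\veps\to0$. Then
\[
y=py,\qquad yT=p,\qquad\nm{Ty}\le C.
\]
Put $e=Ty$ and $b=ay$. Then $e$ maps $\cH$ into $W$, and $be=apy=b$. Also
\begin{equation}\label{bT}
b(1-ua)\xi=ayT\xi=a\xi\qquad(\xi\in\cN),
\end{equation}
and therefore $\nm b\ge m$.

By \eqref{kappa} there is $k$ in the unit ball of $\cM$ with $\nm{b(ek)b}=\nm{bkb}\ge\nm b^2/(4C)$. Apply Lemma \ref{amp} in $\cM$ to $b$ and $ek$, with $t=3C$. We obtain a scalar multiple $h$ of $ek$ such that
\[
\nm h\le12C^3/m,\qquad\nm{b^h}\ge3Cm.
\]
Since $b^h=(1-bh)^{-1}b=b^he$ and $\nm e\le C$, the restriction of $b^h$ to $W$ has norm at least $3m$. Choose $\eta\in W$ with $\nm{b^h\eta}>2m\nm\eta$. As $h$ maps into $W$, there is $\xi\in\cN$ with $(1-ua)\xi=\eta+hb^h\eta$. By \eqref{bT},
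\[
a\xi=(b+bhb^h)\eta=b^h\eta,\qquad\text{and hence}\qquad(1-(u+h)a)\xi=\eta.
\]
Thus $\nm{a\xi}>2m\nm{(1-(u+h)a)\xi}$. This strict inequality, at the single vector $\xi$, survives if $h$ is replaced by a strongly close element of $\cA$ of no greater norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{left}]
By \eqref{disteq}, $m(0)=\nm{a|_\cN}\ge\dist(a,L)/C>0$. Starting with $u_0=0$, use Lemma \ref{step} to define $u_{n+1}=u_n+h_n$; if $m(u_n)=\infty$, take $h_n=0$. Then $m(u_n)\ge2^nm(0)$, and $u_n$ converges to some $u$ with
\[
\nm u\le24C^3/m(0)\le D/\dist(a,L).
\]
Suppose $1=l+x(1-ua)$ with $l\in L$ and $x\in\cA$. Then $\nm\xi\le\nm x\nm{(1-ua)\xi}$ for all $\xi\in\cN$. It follows that $m(v)\le2\nm a\nm x$ for all $v$ near $u$. This contradicts $m(u_n)\to\infty$.
\end{proof}

\begin{thm}\label{hilb}
{\rm(a)} Every proper closed left ideal of $A$ is an intersection of maximal modular left ideals.

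\noindent{\rm(b)} Every irreducible left module over $A$, or over $\cA$, is isomorphic to a closed invariant subspace $X$ of the Hilbert space $\cH$. For any unit vectors $\xi_1,\xi_2\in X$ there is $k\in\cA$ with $k\xi_1=\xi_2$ and $\nm k\le2D^2$.
\end{thm}

\begin{proof}
(a) Let $L$ be a closed left ideal of $A$, hence of $\cA$, and let $a\in A\setminus L$. Take $u$ from Theorem \ref{left}, and a maximal left ideal $L'$ of $\cA$ containing $L$ and $1-ua$. Then $a\notin L'$. So $L'\cap A$ is a maximal modular left ideal of $A$ which contains $L$ but not $a$.

(b) An irreducible $A$-module is an irreducible $\cA$-module, so it has the form $\cA/L$ with $L$ a maximal left ideal. By \eqref{disteq} with $a=1$, there is a unit vector $\xi\in\cH$ with $L\xi=0$. Let $a\in\cA\setminus L$, and take $u$ from Theorem \ref{left}. Maximality of $L$ forces $1-ua\in L$, so $ua\xi=\xi$. Consequently
\[
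D^{-1}\dist(a,L)\le\nm{a\xi}\le\dist(a,L).
\]
So $a+L\mapsto a\xi$ is a Banach module isomorphism of $\cA/L$ onto the closed subspace $X=\cA\xi$.

Write $\xi_1=a_1\xi$ and $\xi_2=a_2\xi$, where we may take $\nm{a_2}\le2D$. Since $\dist(a_1,L)\ge1$, there is $u$ with $\nm u\le D$ and $u\xi_1=\xi$. Take $k=a_2u$.
\end{proof}

\section{A separable ultraprime Banach algebra is primitive.}

In the proof of Theorem \ref{main} there is some freedom in the choice of the $k_n$. For an ultraprime algebra we can use it to make the resulting representation faithful.

\begin{thm}\label{prim}
Let $B$ be a non-zero separable $\kappa$-ultraprime Banach algebra. There is an irreducible representation $\pi$ of $B$ on a Banach space such that
\[
\frac{\kappa^2}8\nm x\le\nm{\pi(x)}\le\nm x\qquad(x\in B).
\]
The algebra $B$ is both left and right primitive.
\end{thm}

\begin{proof}
Let $(d_j)_{j\ge0}$ be dense in the unit sphere of $B$, and fix $N\ge1$ with $2^{-N}\le\kappa^2/8$. For any $b\in B$ and any $j$, two uses of the hypothesis give $s,t$ in the unit ball with
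\[
\nm{bsd_jtb}\ge\kappa\nm{bsd_j}\nm b\ge\kappa^2\nm b^2.
\]
So we may run the construction of Theorem \ref{main}, from any $a\ne0$ and with $\kappa^2$ in place of $\kappa$ in \eqref{kn} and \eqref{tail}, in such a way that
\[
k_n=s_nd_jt_n,\quad\nm{s_n},\nm{t_n}\le1,\qquad\text{whenever }jN\le n<(j+1)N.
\]

The element $1-au$ is not invertible in $B^+$, and it has no left inverse. For if $y(1-au)=1$, then $y(1-au_n)$ is invertible for large $n$. So is $1-au_n$, which makes $y$, and hence $1-au$, invertible. Let $L$ be a maximal left ideal of $B^+$ containing $1-au$, and let $\pi$ be the contractive representation on $B^+/L$. Since $\pi(au)$ fixes the non-zero vector $1+L$, this representation is irreducible on $B$, and $1-\pi(au)$ is not invertible.

Fix $j$ and put $m=jN$. By \eqref{add}, $1-au=(1-au_m)(1-b_m(u-u_m))$, and the first factor is invertible. Hence $\nm{\pi(b_m(u-u_m))}\ge1$. Split the series $u-u_m=\sum_{n\ge m}\zeta_nk_n$ at $n=m+N$, and apply \eqref{tail} to each part. This gives
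\[
1\le\nm{b_m}\left(\frac{4\nm{\pi(d_j)}}{\kappa^2\nm{b_m}}+\frac4{\kappa^2\nm{b_{m+N}}}\right)
\le\frac4{\kappa^2}\left(\nm{\pi(d_j)}+2^{-N}\right).
\]
Thus $\nm{\pi(d_j)}\ge\kappa^2/8$ for every $j$, and the lower bound follows by density. So $B$ is left primitive. The opposite algebra is also $\kappa$-ultraprime, so $B$ is right primitive as well.
\end{proof}

We deduce Dixmier's theorem for the algebras of Section 2.

\begin{thm}\label{dix}
Let $A$ be an operator algebra with the total reduction property, and let $I\ne A$ be a closed prime ideal. Then $A/I$ is ultraprime. If $A/I$ is separable, it is left and right primitive.
\end{thm}

\begin{proof}
We keep the earlier notation. Let $\Pi$ be the family of representations of $\cA$ given by Theorem \ref{hilb}(b), one for each maximal left ideal of $\cA$ containing $I$. They are contractive, and their kernels intersect in $I$, because $\cA/I$ is semisimple. Put $\delta=1/(8C)$.

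Let $a\in A$ with $\nm{a+I}=1$. Let $J_a$ be the kernel of the direct sum of those $\pi\in\Pi$ for which $\nm{\pi(a)}\le\delta$. The character with kernel $A$ is among these, so $I\subset J_a\subset A$. By \eqref{rangeeq}, $\dist(a,J_a)\le\frac12$, so $J_a\ne I$.

Now let $b\in A$ also satisfy $\nm{b+I}=1$. As $I$ is prime, $J_aJ_b\not\subset I$, so some $\pi\in\Pi$ annihilates neither $J_a$ nor $J_b$. Hence there are unit vectors $\xi_1,\xi_2$ with $\nm{\pi(b)\xi_1}>\delta$ and $\nm{\pi(a)\xi_2}>\delta$. Use Theorem \ref{hilb}(b) to send the unit vector in the direction of $\pi(b)\xi_1$ to $\xi_2$. After scaling, we conclude that for all $a,b\in A$ there is $k$ in the unit ball of $\cA$ with
\[
\nm{akb+I}\ge c\nm{a+I}\nm{b+I},\qquad c=\delta^2/(2D^2).
\]
Applying this again to the pair $(akb,b)$ gives $k'$ in the unit ball of $\cA$ with
\[
\nm{a(kbk')b+I}\ge c^2\nm{a+I}\nm{b+I}^2.
\]
Here $kbk'\in A$ and $\nm{kbk'+I}\le\nm{b+I}$. So $A/I$ is $c^2$-ultraprime, and Theorem \ref{prim} completes the proof.
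\end{proof}

\section{A left primitive Banach algebra need not be right primitive.}

We now show that the symmetry in Theorem \ref{prim} is lost without separability.

\begin{defn}
Let $\Lambda$ be an uncountable set, and let $\Delta$ be the set of ordered pairs of distinct elements of $\Lambda$. Let $X$ be the $\ell^1$ space with unit vector basis $(e_F)$ indexed by the finite subsets $F$ of $\Delta$.

For finite $S\subset\Delta$, let $X_S$ be the span of $\{e_F:F\subset S\}$. Writing $F=(F\cap S)\cup(F\setminus S)$ exhibits $X$ as an $\ell^1$-sum of copies of $X_S$, one for each value of $F\setminus S$. Letting an operator on $X_S$ act on every copy gives an operator on $X$ of the same norm, which we call \emph{local on $S$}.

For $\gamma\in\Lambda$, define a contraction $z_\gamma$ on $X$ as follows. If $F$ contains a pair with second coordinate $\gamma$, then $z_\gamma e_F=0$. Otherwise $z_\gamma e_F=e_{F'}$, where $F'$ is obtained from $F$ by deleting all pairs with first coordinate $\gamma$.

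Let $\cB$ be the closed subalgebra of $B(X)$ generated by all the local operators and all the $z_\gamma$.
\end{defn}

The algebra $\cB$ is unital, and $z_\gamma\ne0$ because $z_\gamma e_\emptyset=e_\emptyset$. For $(\alpha,\beta)\in\Delta$, put $y_{\alpha\beta}e_F=e_{F\cup\{(\alpha,\beta)\}}$. This is a contraction, local on $\{(\alpha,\beta)\}$, so it commutes with every operator which is local on a set not containing $(\alpha,\beta)$. Evaluating on the basis, we find that
\begin{equation}\label{rel}
z_\alpha y_{\alpha\beta}=z_\alpha,\qquad z_\beta y_{\alpha\beta}=0,\qquad z_\gamma y_{\alpha\beta}=y_{\alpha\beta}z_\gamma\quad(\gamma\ne\alpha,\beta).
\end{equation}

\begin{thm}\label{oneside}
The Banach algebra $\cB$ is ultraprime and left primitive, but it is not right primitive.
\end{thm}

\begin{proof}
Let $v,w\in X$ with $\nm v=1$. Approximate $v$ and $w$ by vectors in some $X_S$, and use a rank one operator on $X_S$. This gives a local operator $T$ with $\nm T\le\nm w$ and $\nm{w-Tv}\le\frac12\nm w$. Repeating with $w-Tv$ in place of $w$ and summing, we obtain $T\in\cB$ with $Tv=w$ and $\nm T\le2\nm w$. So $X$ is a faithful irreducible left module.

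Given non-zero $a,b\in\cB$, choose unit vectors $v_1,v_2$ with $\nm{bv_1}\ge\frac12\nm b$ and $\nm{av_2}\ge\frac12\nm a$. Choose $T\in\cB$ of norm at most $2$ sending $bv_1/\nm{bv_1}$ to $v_2$. Then $\nm{aTb}\ge\frac14\nm a\nm b$, so $\cB$ is $\frac18$-ultraprime.

Suppose now that $\cB$ has a faithful irreducible right module. We may take it to be $Y=\cB/R$, with the quotient norm, where $R$ is a maximal right ideal. Put $\eta=1+R$, so that $\nm\eta=1$. Let $I_\alpha$ be the algebraic two-sided ideal generated by $z_\alpha$. Then $\eta I_\alpha=YI_\alpha$ is a non-zero submodule, so it contains $\eta$. By approximation, there is $w_\alpha\in\cB$ with
\begin{equation}\label{near}
\nm{\eta-\eta w_\alpha}<\tfrac14,
\end{equation}
where $w_\alpha$ is a finite sum of products of generators, and each product has $z_\alpha$ as a factor. Let $E_\alpha\subset\Lambda$ be the finite set of indices involved. That is, $E_\alpha$ contains $\gamma$ for each factor $z_\gamma$, and both coordinates of every pair in $S$ for each factor local on $S$.

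As $\Lambda$ is uncountable, there is $n$ such that $|E_\alpha|\le n$ for infinitely many $\alpha$. Take $2n+2$ of these. They form $(2n+2)(2n+1)/2$ unordered pairs, and at most $(2n+2)n$ of the pairs $\{\alpha,\beta\}$ have $\beta\in E_\alpha$ or $\alpha\in E_\beta$. So we can fix $\alpha\ne\beta$ with $\beta\notin E_\alpha$ and $\alpha\notin E_\beta$.

In each product occurring in $w_\alpha$, the operator $y_{\alpha\beta}$ commutes with every factor to the right of the last $z_\alpha$, because $\beta\notin E_\alpha$. By \eqref{rel}, $w_\alpha y_{\alpha\beta}=w_\alpha$. In each product occurring in $w_\beta$, it commutes with every factor to the right of the last $z_\beta$, because $\alpha\notin E_\beta$. So $w_\beta y_{\alpha\beta}=0$. Now \eqref{near} gives
\[
\tfrac34<\nm{\eta w_\alpha}=\nm{(\eta w_\alpha-\eta w_\beta)y_{\alpha\beta}}<\tfrac12,
\]
which is absurd.
\end{proof}

We do not know whether a separable Banach algebra can be primitive on one side only. By Theorem \ref{prim}, it could not be ultraprime.

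\section{Relation to earlier work.}

For C*-algebras, the conclusions of Theorem \ref{hilb} go back to Segal \cite{Se} and Kadison \cite{K}, and the primitivity in Theorem \ref{dix} to Dixmier \cite{Di}. Those results pass to an amenable operator algebra whenever it is isomorphic to a C*-algebra. Such an isomorphism was obtained by Willis \cite{Wi} for algebras generated by a compact operator, by Gifford \cite{Gi} for algebras of compact operators, and by Marcoux and Popov \cite{MP} for commutative algebras. It does not always exist, as Choi, Farah and Ozawa showed \cite{CFO}, so the general case could not be settled in that way. For background on amenable radical algebras and amenable operator algebras, see Runde's lectures \cite{Ru}. The Hilbert space is essential in Theorem \ref{semi}, in view of \cite{R2}.

The idea of projecting onto a graph comes from \cite{Gi} and \cite{MP}, where it is applied to operators in the commutant. In Theorem \ref{reg} the graph is built from a state instead, and a standard separation argument then yields an element of the algebra itself.

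Mathieu introduced ultraprime algebras in \cite{M}. We know of no earlier proof that the complete ones are semisimple. The element $a^u$ and the rule $a^{u+h}=(a^u)^h$ are the quasi-inverse and its addition formula from the theory of Jordan pairs \cite{Lo}. The use of summable corrections to reach an exact eigenvector is in the spirit of Kadison's transitivity theorem \cite{K} and Sait\^o's noncommutative Lusin theorem \cite{Sa}. The hypothesis of Corollary \ref{ultra}(a) cannot be weakened to semisimplicity of $A^{**}$, by \cite{R}. Nor does ultraprimeness of $A$ make $A^{**}$ semisimple: Daws and Read \cite{DR} showed that $B(\ell^p)^{**}$ is not semisimple for $1<p<\infty$, $p\ne2$.

Weaver \cite{W} constructed a non-separable prime C*-algebra which is not primitive. Since prime C*-algebras are ultraprime \cite{M}, separability is needed for primitivity on either side in Theorem \ref{prim}. Defeating primitivity by means of uncountably many ideals is the method of \cite{W} and of Abrams, Bell and Rangaswamy \cite{ABR}. Their algebras have an involution, which ties the two sides together. The relations \eqref{rel} make the obstruction act on right modules alone. Bergman's ring \cite{Be} was the first to be primitive on one side only, and we know of no earlier example among Banach algebras.

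\begin{thebibliography}{99}

\bibitem{ABR} G. Abrams, J. P. Bell and K. M. Rangaswamy, \emph{On prime nonprimitive von Neumann regular algebras}, Trans. Amer. Math. Soc. \textbf{366} (2014), 2375--2392.

\bibitem{Be} G. M. Bergman, \emph{A ring primitive on the right but not on the left}, Proc. Amer. Math. Soc. \textbf{15} (1964), 473--475.

\bibitem{BL} D. P. Blecher and C. Le Merdy, \emph{Operator algebras and their modules: an operator space approach}, Oxford University Press, 2004.

\bibitem{BD} F. F. Bonsall and J. Duncan, \emph{Complete normed algebras}, Springer, 1973.

\bibitem{CFO} Y. Choi, I. Farah and N. Ozawa, \emph{A nonseparable amenable operator algebra which is not isomorphic to a C*-algebra}, Forum Math. Sigma \textbf{2} (2014), e2.

\bibitem{DR} M. Daws and C. J. Read, \emph{Semisimplicity of $B(E)''$}, J. Funct. Anal. \textbf{219} (2005), 177--204.

\bibitem{Di} J. Dixmier, \emph{Sur les C*-alg\`ebres}, Bull. Soc. Math. France \textbf{88} (1960), 95--112.

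\bibitem{Gi} J. A. Gifford, \emph{Operator algebras with a reduction property}, J. Aust. Math. Soc. \textbf{80} (2006), 297--315.

\bibitem{K} R. V. Kadison, \emph{Irreducible operator algebras}, Proc. Nat. Acad. Sci. U.S.A. \textbf{43} (1957), 273--276.

\bibitem{Lo} O. Loos, \emph{Jordan pairs}, Lecture Notes in Math. \textbf{460}, Springer, 1975.

\bibitem{MP} L. W. Marcoux and A. I. Popov, \emph{Abelian, amenable operator algebras are similar to C*-algebras}, Duke Math. J. \textbf{165} (2016), 2391--2406.

\bibitem{M} M. Mathieu, \emph{Rings of quotients of ultraprime Banach algebras, with applications to elementary operators}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{21} (1989), 297--317.

\bibitem{R2} C. J. Read, \emph{Commutative, radical amenable Banach algebras}, Studia Math. \textbf{140} (2000), 199--212.

\bibitem{R} C. J. Read, \emph{The bidual of a radical operator algebra can be semisimple}, Pacific J. Math. \textbf{273} (2015), 443--460.

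\bibitem{Ru} V. Runde, \emph{Lectures on amenability}, Lecture Notes in Math. \textbf{1774}, Springer, 2002.

\bibitem{Sa} K. Sait\^o, \emph{Non-commutative extension of Lusin's theorem}, T\^ohoku Math. J. \textbf{19} (1967), 332--340.

\bibitem{Se} I. E. Segal, \emph{Irreducible representations of operator algebras}, Bull. Amer. Math. Soc. \textbf{53} (1947), 73--88.

\bibitem{W} N. Weaver, \emph{A prime C*-algebra that is not primitive}, J. Funct. Anal. \textbf{203} (2003), 356--361.

\bibitem{Wi} G. A. Willis, \emph{When the algebra generated by an operator is amenable}, J. Operator Theory \textbf{34} (1995), 239--249.

\end{thebibliography}

\end{document}
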